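\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\sym}{\mathrm{sym}}

\begin{document}
\title[Einstein metrics near Kummer orbifolds]{Einstein metrics near\\ flat Kummer orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Page asked in 1981 whether a Ricci-flat metric can be obtained from a flat
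orbifold $T^4/\{\pm1\}$ by gluing in Eguchi-Hanson spaces of both
orientations. We prove that the answer is no for every flat torus outside a
proper real analytic subset, as predicted by Ozuch. For these tori, every
nearby Einstein four-manifold is a hyperk\"ahler K3 surface. We also prove
Ozuch's conjecture that, on any flat torus, it is impossible to reverse
exactly one of the sixteen Eguchi-Hanson spaces. As an application, we find
compact flat four-orbifolds with isolated singularities which are not limits
of smooth Einstein manifolds.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^4,g)$ be an oriented Einstein manifold, with $Ric(g)=\lambda g$. Its
curvature operator preserves the splitting
$\Lambda^2=\Lambda^+\oplus\Lambda^-$, and the two blocks are
\begin{align}
R^{\pm}=W^{\pm}+\frac{\lambda}{3}\,I .
\end{align}
The metric is locally hyperk\"ahler when one of the blocks vanishes. It is an
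old problem to decide whether every closed Ricci-flat four-manifold is of this
kind.

A natural place to look for other examples is near an orbifold. Non-collapsed
sequences of Einstein four-manifolds of bounded diameter subconverge to
Einstein orbifolds, and Ricci-flat asymptotically locally Euclidean (ALE)
spaces appear as bubbles \cite{And89,BKN,Tian,CN}. By an \emph{Einstein
desingularization} of a compact four-orbifold $X$ we will mean a sequence
$(M_n,g_n)$ of closed connected Einstein four-manifolds, with Einstein
constants bounded below, which converges to $X$ in the Gromov-Hausdorff sense.
We assume nothing about the topology of $M_n$, the sign of the Einstein
constants, stability, or the relative sizes of the bubbles.

\subsection{The Kummer orbifolds}
For a lattice $L\subset\RR^4$, the flat orbifold
\begin{align}
X_L=(\RR^4/L)/\{\pm1\}
\end{align}
has sixteen singular points, each modeled on $\RR^4/\{\pm1\}$. Gibbons-Pope
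and Page proposed to construct hyperk\"ahler metrics on the K3 surface by
replacing these points with small Eguchi-Hanson spaces, all with the same
orientation \cite{GP,Page78}. This was carried out in \cite{Top,LS,Don}. In
1981, Page asked whether a Ricci-flat metric can still be obtained when some
of the orientations are reversed \cite{Page81}. Such a metric would have
holonomy $SO(4)$.

Biquard's obstruction $\det R^+=0$ to gluing in an Eguchi-Hanson space
\cite{Biq1} vanishes on a flat orbifold, so the question is about the
interaction of the bubbles with each other. Brendle and Kapouleas found a
nonzero obstruction for the lattice $\ZZ^4$ and a chessboard configuration of
maximal symmetry \cite{BK}. Ozuch derived necessary polynomial equations for
general lattices and configurations \cite{OzHigher}. From a count of equations
and parameters, he predicted that a generic flat metric has no Einstein
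desingularization with mixed orientations. Our main result confirms this.

Let us call $X_L$ \emph{hyperk\"ahler-rigid} if, in every Einstein
desingularization of $X_L$, the manifold $(M_n,g_n)$ is a hyperk\"ahler K3
surface for all large $n$.

\begin{theorem}\label{main}
There is a real analytic function $\mathcal F$ on $GL^+(4,\RR)$, not
identically zero, such that $X_{G\ZZ^4}$ is hyperk\"ahler-rigid whenever
$\mathcal F(G)\neq0$. In particular, $X_L$ is hyperk\"ahler-rigid for all $L$
in an open dense set of full measure.
\end{theorem}

The proof also locates some of these lattices. Call a lattice
$\Gamma\subset\RR^3$ \emph{generic} if the lengths of the primitive vectors of
the dual lattice $\Gamma^*$, one from each pair $\pm k$, are linearly
independent over $\QQ$. Almost every $\Gamma$ is generic
(Lemma~\ref{genlem}). For $\theta\in\RR^3$ and $\ell>0$, let
\begin{align}\label{Ldef}
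L(\Gamma,\theta,\ell)=(\Gamma\times\{0\})+\ZZ\,(\theta,\ell).
\end{align}

\begin{theorem}\label{long}
Let $\Gamma$ be generic, and assume that $\theta=0$ or
$\theta\notin\QQ\Gamma$. Then $X_{L(\Gamma,\theta,\ell)}$ is
hyperk\"ahler-rigid for all sufficiently large $\ell$.
\end{theorem}

\subsection{One reversed bubble}
For $L=\ZZ^4$, Ozuch showed that it is impossible to reverse exactly one
bubble, and he conjectured that the same holds for every lattice
\cite{OzHigher}. We prove this as well.

\begin{theorem}\label{one}
Let $L\subset\RR^4$ be any lattice. No Einstein desingularization of $X_L$ has
fifteen Eguchi-Hanson bubbles of one orientation and one of the other.
\end{theorem}

\subsection{Non-orientable examples}
It is a long-standing question which Einstein orbifolds are limits of smooth
Einstein manifolds \cite{AndSurvey}. Ozuch proved that spherical and
hyperbolic four-orbifolds with a singularity $\RR^4/\{\pm1\}$ are not
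\cite{OzInt}. Theorem~\ref{long} gives examples with Einstein constant zero.
We know of no earlier Ricci-flat example with isolated singularities.

\begin{theorem}\label{nolimit}
There are compact flat four-orbifolds with exactly eight singular points, each
modeled on $\RR^4/\{\pm1\}$, which have no Einstein desingularization.
\end{theorem}

\subsection{Outline of the argument}
In Sections~\ref{estimates} and~\ref{leading}, we show that a
desingularization with mixed orientations produces a nontrivial solution of a
finite system of \emph{balancing equations}. These say that the Weyl curvature
created by the bubbles of one orientation annihilates the K\"ahler form of
each bubble of the other orientation. Equations of this type are due to
Biquard, Brendle-Kapouleas, and Ozuch \cite{Biq1,BK,OzHigher}. We give a
direct derivation in which $R^+$ and $R^-$ are normalized separately, so that
the sixteen scales may tend to zero at unrelated rates.

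The main point is to show that these equations have no solution. Their
coefficients are $375$ lattice sums. In Section~\ref{balancing}, we treat the
coefficients as independent variables, and show that a solution can exist only
on an algebraic hypersurface. This does not follow from Sard's theorem alone,
because the interaction energy of some configurations vanishes for all values
of the coefficients. These are handled by Fourier analysis on the group of
sixteen singular points. In Section~\ref{sums}, we prove that the $375$ sums
are algebraically independent functions of the lattice. The proofs are
completed in Section~\ref{completion}.

\subsection{Remarks}
We do not answer Page's question for the lattices in the zero set of
$\mathcal F$, apart from Theorem~\ref{one}. The balancing equations cannot do
so, since Ozuch has found solutions of them for $L=\ZZ^4$ \cite{OzHigher}.

To identify the bubbles, we use a theorem from a recent preprint of Yan
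\cite{Yan}, stated in Section~\ref{degen}. If the bubbles are assumed to be
Eguchi-Hanson spaces, as in the questions of Page and Ozuch, then that theorem
is not needed.

\section{The model spaces}\label{models}

In this section we describe the curvature of an Eguchi-Hanson space at
infinity and its sum over a lattice. We then recall the structure of
degenerating sequences.

\subsection{Two-forms on $\RR^4$}
Identify two-forms on $\RR^4$ with skew endomorphisms by
$\omega(u,v)=\langle\omega u,v\rangle$, and use the inner product
$\langle\omega,\omega'\rangle=-\frac14\mathrm{tr}(\omega\omega')$. Elements of
$\Lambda^+$ commute with those of $\Lambda^-$, and $\omega^2=-|\omega|^2I$ for
$\omega\in\Lambda^\pm$. Let $\cH_\pm$ be the space of trace-free symmetric
endomorphisms of $\Lambda^\pm$, and put
\begin{align}
\cH=\mathrm{Hom}(\cH_-,\cH_+),\qquad
[\omega]=\omega\otimes\omega-\tfrac13|\omega|^2I\in\cH_\pm
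\quad(\omega\in\Lambda^\pm).
\end{align}
For $z\neq0$, let $\rho_z:\Lambda^-\to\Lambda^+$ be the isometry determined by
$(\rho_z\eta)z=\eta z$. Define $K(z)\in\cH$ by
\begin{align}\label{Kdef}
K(z)Q=|z|^{-6}\rho_zQ\rho_z^{-1},\qquad\text{so that}\qquad
K(z)[\eta]=|z|^{-6}[\rho_z\eta].
\end{align}
Reversing the orientation replaces $K$ by its transpose.

For $\xi\in\Lambda^+$ and $\eta\in\Lambda^-$, let
$q_{\xi\eta}(z)=\langle\xi z,\eta z\rangle$. Then $K(z)=|z|^{-10}Y(z)$, where
$Y$ is the $\cH$-valued quartic polynomial with
\begin{align}\label{Ydef}
\langle[\xi],Y(z)[\eta]\rangle
=q_{\xi\eta}(z)^2-\tfrac13|\xi|^2|\eta|^2|z|^4.
\end{align}
Since $q_{\xi\eta}$ is harmonic and
$|\nabla q_{\xi\eta}|^2=4|\xi|^2|\eta|^2|z|^2$, the polynomial $Y$ is
harmonic. Hobson's formula therefore gives
\begin{align}\label{hobson}
K=\frac1{384}\,Y(\partial)|z|^{-2}.
\end{align}

Let $\sigma=\mathrm{diag}(1,1,1,-1)$. Conjugation by $\sigma$ identifies
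$\Lambda^-$ with $\Lambda^+$, and hence $\cH$ with $\mathrm{End}(\cH_+)$. We
denote the symmetric endomorphisms by $\cH^{\sym}\subset\cH$. By \eqref{Ydef},
under this identification
\begin{align}\label{reflect}
Y(\sigma z)=Y(z)^t.
\end{align}

\subsection{The Eguchi-Hanson metric}
This is the metric
\begin{align}
g_{EH}=\frac{dr^2}{1-r^{-4}}
+r^2\big(\sigma_1^2+\sigma_2^2+(1-r^{-4})\sigma_3^2\big)
\end{align}
on $N=T^*S^2$, where $\sigma_1,\sigma_2,\sigma_3$ is the standard coframe of
$S^3$ \cite{EH}. It is asymptotic to $\RR^4/\{\pm1\}$. Fix an asymptotic chart
$z$, and suppose first that $W^+=0$ in the orientation of this chart. Then
$\Lambda^+N$ is trivialized by parallel forms, which we identify with their
limits at infinity. The zero section $\Sigma$ is holomorphic for one of the
corresponding K\"ahler structures, whose K\"ahler form is a unit vector
$\zeta\in\Lambda^+$. Thus
\begin{align}\label{period}
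\int_\Sigma\xi=\mathrm{Area}(\Sigma)\,\langle\zeta,\xi\rangle
\qquad(\xi\in\Lambda^+).
\end{align}
The eigenvalues of $W^-$ are $8r^{-6},-4r^{-6},-4r^{-6}$. The simple one
belongs to the anti-self-dual form which agrees with $\zeta$ on the radial
direction; see \cite{EH} or \cite[Section 1]{OzHigher}.

In a chart of the opposite orientation, we have $W^-=0$ and
$\zeta\in\Lambda^-$. The description just given then reads
\begin{align}\label{EHasym}
W^+=12\,K(z)[\zeta]+o(r^{-6}),
\end{align}
and the first derivatives of the error are $o(r^{-7})$.

\subsection{The lattice sums}
Let $T=\RR^4/L$. The singular set of $X_L$ is identified with the group
$S=\frac12L/L\cong(\ZZ/2)^4$. The series
\begin{align}
K_L(z)=\sum_{w\in L}K(z+w)
\end{align}
converges absolutely to an even function on $T\setminus\{0\}$. We denote its
restriction to the half periods by
\begin{align}
\tau_L:S\setminus\{0\}\to\cH .
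\end{align}
It has $15\cdot25=375$ components.

\begin{lemma}\label{Kexact}
For $\xi\in\Lambda^+$ and $\eta\in\Lambda^-$, the two-form
$(K_L(z)[\eta])\xi$ is exact on $T\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $f=q_{\xi\eta}(\partial)|z|^{-2}$, with Hessian $H$, and let
$\alpha=\langle\eta\nabla f,\cdot\rangle$. Then $d\alpha=\eta H+H\eta$, so
\begin{align*}
\langle d\alpha,\omega\rangle
=-\tfrac14\mathrm{tr}\big(H(\omega\eta+\eta\omega)\big).
\end{align*}
For $\omega\in\Lambda^-$ this is a multiple of $\mathrm{tr}\,H=0$. For
$\omega\in\Lambda^+$ it equals $\frac12q_{\omega\eta}(\partial)f$. Polarizing
\eqref{Ydef} in $\xi$ and using \eqref{hobson}, we get
$d\alpha=192\,(K[\eta])\xi$. The coefficients of $\alpha$ are homogeneous of
degree $-5$, so $\alpha$ can be summed over $L$.
\end{proof}

\subsection{Degenerating sequences}\label{degen}
The next proposition collects known results. Near a singular point $x$, we use
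flat coordinates $z$ centered at $x$, and $r=|z|$.

\begin{proposition}\label{structure}
Let $(X,g_0)$ be a compact flat four-orbifold with finite singular set $S$,
each point of which is modeled on $\RR^4/\{\pm1\}$. Let $(M_n,g_n)$ be an
Einstein desingularization. After passing to a subsequence, there are
constants $\beta\in(0,1)$ and $r_0,C>0$, scales
$\epsilon_x=\epsilon_{x,n}\to0$, and Eguchi-Hanson spaces $N_x$ with
asymptotic charts, for $x\in S$, with the following properties. The manifold
$M_n$ is obtained from $X$ by replacing each ball $\{r<\epsilon_x/r_0\}$ with
a compact part of $N_x$, attached by dilation by $\epsilon_x$, and
\begin{itemize}
\item[(a)] $g_n\to g_0$ in $C^6$ on compact subsets of $X\setminus S$;
\item[(b)] $\epsilon_x^{-2}g_n\to g_{EH}$ in $C^6$ on compact subsets of $N_x$;
\item[(c)] on the neck $\epsilon_x/r_0\leq r\leq r_0$, for $0\leq k\leq6$,
\begin{align}\label{neck}
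r^k|\partial^k(g_n-g_0)|\leq C\kappa,\qquad
\kappa=r^\beta+(\epsilon_x/r)^\beta .
\end{align}
\end{itemize}
\end{proposition}

\begin{proof}
The Einstein constants are bounded above by Myers' theorem, the volumes
converge \cite{Colding}, and the $L^2$ norms of the curvature are bounded
\cite{CN}. Hence a tree of Ricci-flat ALE orbifolds forms at each singular
point \cite{And89,BKN,Bando}. The outermost one is non-flat and has asymptotic
volume ratio $1/2$. By the equality case of the Bishop-Gromov inequality it
has no singular point, so it is the whole tree. Yan's theorem
\cite[Theorem 1.3]{Yan} states that a Ricci-flat ALE four-manifold whose group
at infinity has order two is homothetic to the Eguchi-Hanson space.

The identification satisfying (a), (b), and (c) is Ozuch's weighted comparison
of $g_n$ with a glued metric \cite[Sections 1 and 6]{OzI}, which rests on
Bando's curvature estimate in the necks \cite{Bando}. The elements of $O(4)$
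used to attach the bubbles converge along a subsequence, and we absorb them
into the charts and the identifications.
\end{proof}

When $X=X_L$, we orient $M_n$ by the orientation of $\RR^4$. Then
$S=S_+\sqcup S_-$, where $x\in S_\pm$ if $W^\pm$ vanishes on $N_x$. For
$x\in S_\pm$, we let $\zeta_x\in\Lambda^\pm$ be the unit vector of $N_x$
described above.

\section{Estimates for the self-dual curvature}\label{estimates}

Throughout this section and the next, we fix a sequence as in
Proposition~\ref{structure} with $X=X_L$ and $S_-\neq\emptyset$. Its Einstein
constants are $\lambda_n$. Constants denoted $C$ do not depend on $n$, and we
pass to subsequences without comment. The curvatures $W^+$ and $R^+$ are those
of $g_n$, viewed as endomorphisms of $\Lambda^+$.

On an Einstein four-manifold, $W^+$ is divergence-free and satisfies
\begin{align}\label{weitz}
\nabla^*\nabla W^+=R^+*W^+,
\end{align}
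where $*$ is a universal bilinear map. We regard \eqref{weitz} as a linear
equation for $W^+$. Any divergence-free section $w$ of the bundle with fiber
$\cH_+$ satisfies the refined Kato inequality
\begin{align}\label{kato}
|\nabla w|^2\geq\tfrac53\big|\nabla|w|\big|^2
\end{align}
where $w\neq0$; see \cite[proof of Lemma 4]{GL} and \cite{CGH}. Consequently,
$u=|W^+|^{1/3}$ satisfies
\begin{align}\label{subsol}
\Delta u\geq-C|R^+|u\qquad\text{where }u>0.
\end{align}
The use of such inequalities to improve curvature decay goes back to
\cite{BKN,Bando}.

\begin{lemma}\label{barrier}
There is $r_1\in(0,r_0)$ such that, for each $x\in S$ and with
$\epsilon=\epsilon_x$, on the annulus $\epsilon/r_1\leq r\leq r_1$ we have
\begin{align}\label{twosided}
|W^+|\leq C\Big(\sup_{r=r_1}|W^+|
+\frac{\epsilon^6}{r^6}\sup_{r=\epsilon/r_1}|W^+|\Big).
\end{align}
\end{lemma}

\begin{proof}
By \eqref{neck} and \eqref{subsol}, $\Delta u\geq-C_1\kappa r^{-2}u$ on the
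neck, where $u>0$. For a constant $D>0$, let
\begin{align*}
\psi_0=1-D\big(r^\beta-(\epsilon/r)^\beta\big),\qquad
\psi_1=r^{-2}\Big(1+D\big(r^\beta-(\epsilon/r)^\beta\big)\Big).
\end{align*}
The flat Laplacian satisfies $\Delta_0r^a=a(a+2)r^{a-2}$. As $\beta<1$, this
gives
\begin{align*}
\Delta_0\psi_0\leq-D\beta\kappa r^{-2},\qquad
\Delta_0\psi_1\leq-D\beta\kappa r^{-4}.
\end{align*}
Where $D\kappa\leq1/2$, the functions $\psi_0$ and $r^2\psi_1$ lie between
$1/2$ and $3/2$, and $|(\Delta-\Delta_0)\psi_j|\leq C_2\kappa r^{-2}\psi_j$
with $C_2$ independent of $D$. Take $D=2(C_1+C_2)/\beta$, and then choose
$r_1$ with $4Dr_1^\beta\leq1$. On the annulus, we obtain
$\Delta\psi_j<-C_1\kappa r^{-2}\psi_j$.

If $\psi$ is a positive combination of $\psi_0$ and $\psi_1$, then $u/\psi$
has no positive interior maximum. Hence
\begin{align*}
u\leq2\psi_0\sup_{r=r_1}u+2(\epsilon/r_1)^2\psi_1\sup_{r=\epsilon/r_1}u,
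\end{align*}
and \eqref{twosided} follows by cubing.
\end{proof}

Let $\Omega_\delta$ be the complement in $X$ of the open balls of radius
$\delta$ about $S$. Let $D_x\subset M_n$ be the compact region containing the
bubble at $x$ and bounded by $\{r=r_1\}$. Define
\begin{align}\label{mdef}
m_n=\max\Big\{\sup_{\Omega_{r_1}}|R^+|,\ \max_{y\in S_-}\epsilon_y^4\Big\}>0.
\end{align}
Note that $|\lambda_n|\leq Cm_n$, and that the scales at $S_+$ do not appear
in \eqref{mdef}.

\begin{proposition}\label{bounds}
For $y\in S_-$, we have $|W^+|\leq C(m_n+\epsilon_y^4r^{-6})$ on
$\epsilon_y/r_1\leq r\leq r_1$. For $x\in S_+$, we have $|W^+|\leq Cm_n$ on
all of $D_x$.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{twosided}, since
$|W^+|\leq C\epsilon_y^{-2}$ on $\{r=\epsilon_y/r_1\}$.

For the second, let $\mu_n$ be the supremum of $|W^+|$ on the part of $D_x$
inside $\{r=\epsilon_x/r_1\}$. By \eqref{twosided}, it suffices to bound
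$\mu_n/m_n$. Suppose that $\mu_n/m_n\to\infty$. Write \eqref{weitz} in the
metric $\epsilon_x^{-2}g_n$. Its coefficient $\epsilon_x^2R^+$ tends to zero
on compact subsets of $N_x$. By \eqref{twosided} and elliptic estimates,
$W^+/\mu_n$ converges to a nonzero section $w$ on $N_x$ with
$\nabla^*\nabla w=0$ and $w=O(r^{-6})$. In a parallel frame of
$\Lambda^+N_x$, the components of $w$ are decaying harmonic functions. So
$w=0$, a contradiction.
\end{proof}

\section{Identification of the leading term}\label{leading}

Outside the bubbles, we identify $\Lambda^+(g_n)$ with the constant bundle
$\Lambda^+$ by means of the symmetric square root of $g_0^{-1}g_n$. We lift
all functions on $X\setminus S$ to $T\setminus S$. For $y\in S_-$, let
\begin{align}\label{etadef}
a_y=\lim_{n\to\infty}\epsilon_y^4/m_n\in[0,1],\qquad
\eta_y=\sqrt{a_y}\,\zeta_y .
\end{align}
The goal of this section is the following.

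\begin{theorem}\label{limit}
The vectors $\eta_y$ are not all zero. On compact subsets of $X\setminus S$,
\begin{align}\label{limiteq}
\frac{R^+}{m_n}\longrightarrow12\sum_{y\in S_-}K_L(z-y)[\eta_y].
\end{align}
For every $x\in S_+$,
\begin{align}\label{kernel}
\Big(\sum_{y\in S_-}\tau_L(x-y)[\eta_y]\Big)\zeta_x=0.
\end{align}
\end{theorem}

By Proposition~\ref{bounds} and \eqref{weitz}, $W^+/m_n$ converges in $C^2$ on
compact subsets of $T\setminus S$ to a harmonic $\cH_+$-valued function
$\Phi$. It is $O(r^{-6})$ at the points of $S_-$. It is bounded, hence smooth,
at the points of $S_+$. Put
\begin{align}
\Psi=\lim\frac{R^+}{m_n}=\Phi+\frac13\Big(\lim\frac{\lambda_n}{m_n}\Big)I .
\end{align}

\subsection{Matching across the necks}

\begin{lemma}\label{match}
Near $y\in S_-$, we have $\Phi=12K(z)[\eta_y]+O(r^{-5})$. For $x\in S_+$, the
sections $R^+/m_n$ converge on compact subsets of $N_x$ to the parallel
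section with value $\Psi(x)$.
\end{lemma}

\begin{proof}
Fix a singular point with scale $\epsilon$, and let $w_n$ be the
$\cH_+$-valued function which represents $W^+$ on its neck. Let
$\omega=m_n+\epsilon^4r^{-6}$ at a point of $S_-$, and $\omega=m_n$ at a point
of $S_+$. Elliptic estimates at scale $r$ give
$r^k|\partial^kw_n|\leq C\omega$ for $k\leq2$ on
$2\epsilon/r_1\leq r\leq r_1/2$. By \eqref{neck}, the connection form of
$\Lambda^+$ is $O(\kappa/r)$, while its derivative and $R^+$ are
$O(\kappa/r^2)$. Hence \eqref{weitz} implies
\begin{align}\label{almost}
|\Delta_0w_n|\leq C\kappa r^{-2}\omega .
\end{align}

For a harmonic function $\phi$, consider the Euclidean flux
\begin{align*}
\Fl_\phi(w;s)=\int_{|z|=s}(\phi\,\partial_rw-w\,\partial_r\phi).
\end{align*}
At a point of $S_-$, let $\phi$ be any homogeneous harmonic polynomial of
degree four. At a point of $S_+$, let $\phi=r^{-2}$. In both cases
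$r^2|\phi|\omega\leq Cm_n$. So Green's formula and \eqref{almost} give, for
fixed $\delta<r_1/2$ and large $n$,
\begin{align}\label{flux}
\big|\Fl_\phi(w_n;\delta)-\Fl_\phi(w_n;\epsilon/\delta)\big|
\leq Cm_n\int_{\epsilon/\delta}^{\delta}\kappa\,\frac{dr}{r}
\leq Cm_n\delta^\beta .
\end{align}
We divide by $m_n$, let $n\to\infty$, and then let $\delta\to0$.

At $y\in S_-$, the functions $\epsilon^2w_n(\epsilon z)$ converge to the
self-dual Weyl curvature of $N_y$, and the flux scales by $\epsilon^4$. By
\eqref{EHasym} and \eqref{flux}, the harmonic functions $\Phi$ and
$12a_yK[\zeta_y]$ have the same flux against every such $\phi$. These fluxes
determine the term of degree $-6$ in the expansion of $\Phi$ into homogeneous
harmonic functions. This proves the first statement.

At $x\in S_+$, Proposition~\ref{bounds} shows that $W^+/m_n$ converges on
$N_x$ to a bounded harmonic section of a flat trivial bundle. Since $N_x$ is
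Ricci-flat, this section is parallel by Yau's Liouville theorem \cite{Yau}.
Call its value $w_\infty$. The flux of a constant $w$ against $r^{-2}$ is
$4\pi^2w$, so \eqref{flux} gives $w_\infty=\Phi(x)$.
\end{proof}

\subsection{Vanishing of periods}
On an Einstein manifold, the curvature of the connection on $\Lambda^+$ is a
constant multiple of the $\Lambda^+$-valued two-form
$\sum_ae_a\otimes R^+e_a$, where $\{e_a\}$ is an orthonormal frame. This
description is also used in \cite{Biq2,OzHigher}. We combine it with the
following consequence of Coulomb gauge fixing, in the style of \cite{Uhl}.

\begin{lemma}\label{exact}
Let $\Omega$ be a compact connected four-manifold with boundary, with
$H^1(\Omega;\RR)=0$. Let $d+A_n$ be $SO(3)$-connections on the trivial bundle,
with $A_n\to0$ in $C^1$. If $t_n>0$ and $F_{A_n}/t_n$ converges uniformly to
$F$, then $F$ is exact.
\end{lemma}

\begin{proof}
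Fix a metric on $\Omega$ and $p>4$. By the implicit function theorem and the
solvability of the Neumann problem, there are gauge transformations tending to
the identity in $W^{2,p}$ after which $d^*A_n=0$ and the normal component of
$A_n$ vanishes on $\partial\Omega$. The limit $F$ is unchanged, and $A_n\to0$
in $C^0$. As $H^1(\Omega;\RR)=0$,
\begin{align*}
\|A_n\|_{W^{1,p}}\leq C\|dA_n\|_{L^p}
\leq C\|F_{A_n}\|_{L^p}+C\|A_n\|_{C^0}\|A_n\|_{L^p}.
\end{align*}
The last term can be absorbed. So $A_n/t_n$ has a weak limit $a$ in $W^{1,p}$,
and $t_n^{-1}A_n\wedge A_n\to0$. Therefore $F=da$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
The group $H^1(\Omega_\delta;\RR)$ is the part of $H^1(T;\RR)$ fixed by $-1$,
which is zero. By Lemma~\ref{exact}, $\Psi\xi$ is exact on each
$\Omega_\delta$, for every constant $\xi\in\Lambda^+$. Let $\Phi_1$ be the
right-hand side of \eqref{limiteq}. By Lemma~\ref{Kexact}, $\Phi_1\xi$ is
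exact on $T\setminus S$.

In particular $(\Phi-\Phi_1)\xi$ is closed for every $\xi$, which means that
$\Phi-\Phi_1$ is divergence-free. By \eqref{kato}, the function
$|\Phi-\Phi_1|^{1/3}$ is subharmonic. By Lemma~\ref{match}, it is
$O(r^{-5/3})$ at each singular point, and comparison with small multiples of
$r^{-2}$ shows that it is bounded. So $\Psi-\Phi_1$ extends to a harmonic
function on $T$, and is constant. A constant two-form which is exact on the
complement of finitely many small balls in $T$ is zero. Hence $\Psi=\Phi_1$,
which is \eqref{limiteq}.

If all the $a_y$ vanished, then $m_n=\sup_{\Omega_{r_1}}|R^+|$ for large $n$.
This would give $\sup_{\Omega_{r_1}}|\Psi|=1$, whereas $\Phi_1=0$.

Finally, let $x\in S_+$. Apply Lemma~\ref{exact} on a disc bundle about
$\Sigma\subset N_x$, with $t_n=\epsilon_x^2m_n$, using the parallel frame of
$\Lambda^+N_x$. By Lemma~\ref{match}, the parallel form $\Psi(x)\xi$ is exact
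there for every $\xi$. By \eqref{period},
$\langle\zeta_x,\Psi(x)\xi\rangle=0$ for all $\xi$. Since $\Psi(x)$ is
symmetric, this is \eqref{kernel}.
\end{proof}

\section{The balancing equations}\label{balancing}

\begin{definition}
A \emph{configuration} is a pair of functions $\xi:S\to\Lambda^+$ and
$\eta:S\to\Lambda^-$ whose supports $A$ and $B$ are nonempty and disjoint.
Given $\tau:S\setminus\{0\}\to\cH$, put
\begin{align}\label{fields}
\Phi^+(x)=\sum_{y\in B}\tau(x-y)[\eta_y],\qquad
\Phi^-(y)=\sum_{x\in A}\tau(x-y)^t[\xi_x].
\end{align}
The configuration is \emph{balanced} for $\tau$ if
\begin{align}\label{bal}
\Phi^+(x)\xi_x=0\quad(x\in A),\qquad\Phi^-(y)\eta_y=0\quad(y\in B).
\end{align}
\end{definition}

\begin{proposition}\label{reduction}
If no configuration is balanced for $\tau_L$, then $X_L$ is
hyperk\"ahler-rigid.
\end{proposition}

\begin{proof}
Otherwise there is an Einstein desingularization, no term of which is a
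hyperk\"ahler K3 surface. Pass to a subsequence as in
Proposition~\ref{structure}. Suppose that $S_+$ and $S_-$ are both nonempty.
Theorem~\ref{limit} gives a nonzero function $\eta$ supported in $S_-$. In the
opposite orientation, it gives a nonzero function $\xi$ supported in $S_+$.
Since $\xi_x$ is a multiple of $\zeta_x$ and $\eta_y$ is a multiple of
$\zeta_y$, the two instances of \eqref{kernel} say that $(\xi,\eta)$ is
balanced.

So one of $S_\pm$ is empty. Then $M_n$ has Euler characteristic $24$ and
signature $\pm16$. This is the equality case of the Hitchin-Thorpe inequality,
and $(M_n,g_n)$ is a hyperk\"ahler K3 surface by \cite{Hitchin}, a
contradiction.
\end{proof}

From now on, $\cH'$ denotes either $\cH$ or $\cH^{\sym}$, and $\cV(\cH')$ is
the vector space of all maps $S\setminus\{0\}\to\cH'$. In both cases,
\begin{align}\label{trans}
\cH'Q=\cH_+\quad\text{and}\quad(\cH')^tP=\cH_-
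\end{align}
for all nonzero $Q\in\cH_-$ and $P\in\cH_+$.

\begin{theorem}\label{bertini}
There is a nonzero polynomial $\cP$ on $\cV(\cH')$ which vanishes at every
$\tau$ admitting a balanced configuration.
\end{theorem}

\subsection{A counting lemma}
The sixteen characters $\chi$ of $S$ take the values $\pm1$. For a
vector-valued function $f$ on $S$, let $\hat f(\chi)=\sum_x\chi(x)f(x)$. The
support of $\hat f$ will be called the \emph{spectrum} of $f$.

For $A\subset S$ and a set $I$ of characters, let $e(A,I)$ be the dimension of
the space of real functions with support in $A$ and spectrum in $I$. Let
$\mathrm{rk}(A,I)$ be the rank of the matrix $(\chi(x))_{x\in A,\chi\in I}$.

\begin{lemma}\label{count}
Let $A,B\subset S$ be disjoint, and let $I,J$ be disjoint sets of characters.
If $e(A,I)\geq2$ and $e(B,J)\geq2$, then
\begin{align}\label{counteq}
e(A,I)+e(B,J)\leq\mathrm{rk}(A,J)+\mathrm{rk}(B,I).
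\end{align}
\end{lemma}

\begin{proof}
We start from the Hilbert-Schmidt estimate behind the uncertainty principle of
Donoho and Stark \cite{DS}. The matrix $\frac14(\chi(x))$ is orthogonal. The
singular values of its $A\times I$ block are at most $1$, and their squares
sum to $|A||I|/16$. Exactly $e(A,I)$ of them equal $1$, and exactly
$\mathrm{rk}(A,I)$ are nonzero. Thus, for any $A$ and $I$,
\begin{align}\label{HS}
e(A,I)\leq\frac{|A||I|}{16}\leq\mathrm{rk}(A,I).
\end{align}
Let $a,b,c,d$ be the cardinalities of $A,B,I,J$. If \eqref{counteq} fails,
then
\begin{align}\label{fail}
1\leq e(A,I)+e(B,J)-\mathrm{rk}(A,J)-\mathrm{rk}(B,I)
\leq\frac{(b-a)(d-c)}{16}.
\end{align}
By symmetry, we may assume $a<b$ and $c<d$. Since $a+b\leq16$ and $c+d\leq16$,
we get $a,c\leq7$ and
\begin{align*}
16\leq(b-a)(d-c)\leq4(8-a)(8-c).
\end{align*}
Also $ac\geq32$, by \eqref{HS}. These conditions force $a=c=6$ and
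$(b-a)(d-c)=16$. Then equality holds in \eqref{fail}, so $e(A,I)=36/16$, which
is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{bertini}}
The set of $\tau$ which admit a balanced configuration is semialgebraic. It
suffices to show that it has measure zero, since its Zariski closure then has
positive codimension \cite[Section 2.8]{BCR}. We enlarge $\cV(\cH')$ to the
space $\widetilde\cV$ of all maps $S\to\cH'$. This is harmless, because
$\tau(0)$ does not appear in \eqref{bal}. Now \eqref{fields} defines
$\Phi^\pm$ on all of $S$, and the Fourier coefficients $\hat\tau(\chi)\in\cH'$
are independent variables.

Fix the supports $A$ and $B$. Write $P_x=[\xi_x]$ and $Q_y=[\eta_y]$, and let
$I$ and $J$ be the spectra of $P$ and $Q$. Then
\begin{align}\label{fourier}
\widehat{\Phi^+}(\chi)=\hat\tau(\chi)\hat Q(\chi),\qquad
\widehat{\Phi^-}(\chi)=\hat\tau(\chi)^t\hat P(\chi).
\end{align}
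The equations \eqref{bal} say that $(\xi,\eta)$ is a critical point, among
configurations with supports $A$ and $B$, of the interaction energy
\begin{align}
E_\tau(\xi,\eta)=\sum_{x,y}\langle P_x,\tau(x-y)Q_y\rangle
=\frac1{16}\sum_\chi\langle\hat P(\chi),\hat\tau(\chi)\hat Q(\chi)\rangle .
\end{align}
By homogeneity, $E_\tau$ vanishes at each of its critical points.

\smallskip
\emph{Case 1: $I\cap J\neq\emptyset$.} These configurations form an open set.
By \eqref{trans}, for each of them the linear function
$\tau\mapsto E_\tau(\xi,\eta)$ is nonzero. So the equation
$E_\tau(\xi,\eta)=0$ defines a smooth hypersurface in the variables
$(\tau,\xi,\eta)$. At a balanced configuration, the projection of this
hypersurface to $\widetilde\cV$ is not a submersion. By Sard's theorem, the
corresponding $\tau$ form a set of measure zero.

\smallskip
In the remaining cases $I\cap J=\emptyset$, and $E_\tau(\xi,\eta)=0$ for every
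$\tau$. We fix $I$ and $J$. Let $\cB_+$ be the semialgebraic set of $\xi$ with
support $A$ and $\sum|\xi_x|^2=1$ for which $P$ has spectrum $I$. Define
$\cB_-$ in the same way. We may assume that both are nonempty, so that
$e(A,I)\geq1$ and $e(B,J)\geq1$.

There are $e(A,I)$ points of $A$ whose values determine every function with
support in $A$ and spectrum in $I$. The values of $\xi$ at these points
determine $P$, and hence determine $\xi$ up to finitely many signs. Allowing
for the normalization,
\begin{align}\label{dimB}
\dim\cB_+\leq3e(A,I)-1,\qquad\dim\cB_-\leq3e(B,J)-1.
\end{align}

Fix $(\xi,\eta)\in\cB_+\times\cB_-$. As $I$ and $J$ are disjoint,
\eqref{trans} and \eqref{fourier} show that $\tau\mapsto(\Phi^+,\Phi^-)$ maps
onto the space of all pairs of functions $S\to\cH_\pm$ with spectra contained
in $J$ and $I$, respectively. In particular, we can prescribe $\Phi^+$ at a
suitable set of $\mathrm{rk}(A,J)$ points of $A$, and independently $\Phi^-$
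at a suitable set of $\mathrm{rk}(B,I)$ points of $B$. These sets depend only
on $A,B,I,J$.

\smallskip
\emph{Case 2: $e(A,I)\geq2$ and $e(B,J)\geq2$.} For a nonzero
$\omega\in\Lambda^\pm$, the map $\cH_\pm\to\Lambda^\pm$ given by
$\Phi\mapsto\Phi\omega$ is onto. So, for fixed $(\xi,\eta)$, the equations
\eqref{bal} define a subspace of $\widetilde\cV$ of codimension at least
$3\,\mathrm{rk}(A,J)+3\,\mathrm{rk}(B,I)$. By \eqref{dimB} and
Lemma~\ref{count}, the union of these subspaces over $\cB_+\times\cB_-$ has
codimension at least two.

\smallskip
\emph{Case 3: $e(A,I)=1$ or $e(B,J)=1$.} By symmetry, assume the former. Then
$\dim\cB_+\leq2$. It is enough to prove the following: for fixed
$\xi\in\cB_+$, the $\tau$ for which some $\eta\in\cB_-$ makes $(\xi,\eta)$
balanced lie in an algebraic set of codimension at least three. Note that
$\Phi^-$ depends only on $\tau$ and $\xi$.

If $\mathrm{rk}(B,I)\geq3$, then $\Phi^-$ can be prescribed at three points
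$y\in B$. The three necessary conditions $\det\Phi^-(y)=0$ have codimension
three.

Suppose that $\mathrm{rk}(B,I)\leq2$. Since $e(A,I)=1$, all the $P_x$ with
$x\in A$ are multiples of one element of $\cH_+$. They all have positive
determinant, so these multiples have the same sign. Thus $\sum P_x\neq0$, and
$I$ contains the trivial character. The vectors $(\chi(y))_{\chi\in I}$ are
then vertices of a cube in an affine hyperplane which misses the origin. No
three vertices of a cube are collinear, so any two or three distinct ones are
linearly independent. It follows that at most two distinct vectors occur for
$y\in B$, and they are independent.

Let $B'\subset B$ be the set on which one of these vectors occurs. Since
$\hat Q$ vanishes on $I$, independence gives $\sum_{y\in B'}Q_y=0$. This says
that $\sum_{y\in B'}\eta_y\otimes\eta_y$ is a positive multiple of the
identity, so the $\eta_y$ with $y\in B'$ span $\Lambda^-$. On the other hand,
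$\Phi^-$ has spectrum in $I$, so it is constant on $B'$. By \eqref{bal}, this
constant is zero. That is a linear condition of codimension five, and $B'$
depends only on $B$ and $I$.

There are finitely many choices of $A,B,I,J$, so the proof is complete. \qed

\section{Asymptotics of the lattice sums}\label{sums}

Fix $\Gamma$ and $\theta$, and write $\tau_\ell$ for the function $\tau_L$ of
the lattice \eqref{Ldef}. We label the half period
$\frac12(\gamma+\nu\theta,\nu\ell)$ by
$(\gamma,\nu)\in\Gamma/2\Gamma\times\ZZ/2$. In this section
\begin{align*}
\cH'=\cH\ \text{ if }\theta\notin\QQ\Gamma,\qquad
\cH'=\cH^{\sym}\ \text{ if }\theta=0.
\end{align*}
When $\theta=0$, the reflection $\sigma$ preserves each coset of $L$ in
$\frac12L$. So $\tau_\ell\in\cV(\cH')$ in both cases, by \eqref{reflect}.

\begin{theorem}\label{independence}
Let $\Gamma$ be generic, and let $\cP$ be a nonzero polynomial on $\cV(\cH')$.
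Then $\cP(\tau_\ell)\neq0$ for all sufficiently large $\ell$.
\end{theorem}

The hypothesis on $\Gamma$ is justified by the following lemma.

\begin{lemma}\label{genlem}
Almost every lattice $\Gamma\subset\RR^3$ is generic.
\end{lemma}

\begin{proof}
Describe $\Gamma^*$ by a positive quadratic form $h$ on $\ZZ^3$. There are
countably many possible relations $\sum c_k\sqrt{h(k,k)}=0$, with finitely
many pairwise non-parallel $k$ and nonzero $c_k\in\QQ$. Each is analytic in
$h$, so we need only show that none holds identically. Let $h_0\geq0$ have
kernel spanned by one of the vectors $k$, and take $h=h_0+tI$. One term of the
relation is a nonzero multiple of $\sqrt t$, while the others are smooth at
$t=0$.
\end{proof}

\subsection{The Fourier expansion}
We expand $\tau_\ell$ in the manner of the Chowla-Selberg formula. For $t>0$,
the Fourier transform of $(|y|^2+t^2)^{-1}$ in $y\in\RR^3$ is
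$\pi|k|^{-1}e^{-2\pi|k|t}$. By \eqref{hobson} and Poisson summation,
\begin{align}\label{poisson}
\sum_{\gamma\in\Gamma}K(y+\gamma,t)
=\frac14\sum_{k\in\Gamma^*\setminus\{0\}}
Y_k\,e^{2\pi\ii k\cdot y-2\pi|k|t},
\qquad Y_k=c\,\frac{Y(k,\ii|k|)}{|k|},
\end{align}
where $c>0$ depends only on $\Gamma$. There is no term with $k=0$, because the
transform of $K$ is $O(|k|^3)$. Note that $Y_{-k}=\overline{Y_k}$, and that
$Y_{mk}=m^3Y_k$ for $m>0$.

The coset labeled $(\gamma,\nu)$ is the union of the layers
$(\Gamma+\frac12\gamma+\frac n2\theta)\times\{\frac n2\ell\}$ with
$n\equiv\nu$ modulo $2$. Since $K$ is even, the layers $n$ and $-n$ contribute
equally. The contribution $\tau^0\in\cV(\cH')$ of the layers with $n=0$ does
not depend on $\ell$. Let $\Pi\subset\Gamma^*$ contain one vector from each
pair $\pm k$ of primitive vectors. Then \eqref{poisson} gives
\begin{align}\label{expansion}
\tau_\ell=\tau^0+\sum_{k\in\Pi}f_k\big(e^{-\pi|k|\ell}\big),
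\end{align}
where $f_k:(-1,1)\to\cV(\cH')$ is the power series
\begin{align}\label{fk}
\begin{split}
f_k(s)&=\sum_{p\geq1}s^p\;h_{k,p}\otimes
\mathrm{Re}\big(e^{\pi\ii p\,k\cdot\theta}\,Y_k\big),\\
h_{k,p}(\gamma,\nu)&=\sum_{mn=p,\ n\equiv\nu}m^3(-1)^{m\,k\cdot\gamma}.
\end{split}
\end{align}
Here $m,n\geq1$. Observe that $f_{-k}=f_k$. The function $h_{k,p}$ depends on
$k$ only through the character $\chi(\gamma)=(-1)^{k\cdot\gamma}$ of
$\Gamma/2\Gamma$, and we also denote it by $h_{\chi,p}$. The primitive vectors
give exactly the seven nontrivial characters.

\begin{lemma}\label{span}
\emph{(i)} The functions $h_{\chi,p}$, with $\chi$ nontrivial and
$p\in\{1,2,4\}$, span all real functions on $S\setminus\{0\}$.

\emph{(ii)} As $e$ ranges over the unit sphere of $\RR^3$, the elements
$Y(e,\ii)$ span $\cH\otimes\CC$ over $\CC$, and their real parts span
$\cH^{\sym}$ over $\RR$.
\end{lemma}

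\begin{proof}
Let $1_0$ and $1_1$ be the indicator functions of $\{\nu=0\}$ and
$\{\nu=1\}$. Then
\begin{align*}
h_{\chi,1}=\chi1_1,\qquad h_{\chi,2}=\chi1_0+8\cdot1_1,\qquad
h_{\chi,4}=\chi1_0+8\cdot1_0+64\cdot1_1 .
\end{align*}
Hence $h_{\chi,4}-h_{\chi,2}=8(1_0+7\cdot1_1)$. On $S\setminus\{0\}$ we also
have $\sum_{\chi\neq1}h_{\chi,2}=-1_0+56\cdot1_1$. So the span contains $1_0$
and $1_1$, and then all $\chi1_0$ and $\chi1_1$. This proves (i).

The complex multiples of the vectors $(e,\ii)$ are Zariski dense in the null
cone of $\CC^4$. So the complex span of the $Y(e,\ii)$ is the span of the
values of $Y$ on that cone. This is an $SO(4)$-invariant subspace, and it is
nonzero by \eqref{Ydef}. Since $\cH\otimes\CC$ is irreducible, it is the whole
space. By \eqref{reflect},
$\mathrm{Re}\,Y(e,\ii)=\frac12\big(Y(e,\ii)+Y(e,-\ii)\big)$ is the symmetric
part of $Y(e,\ii)$, which gives the last statement.
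\end{proof}

\begin{lemma}\label{infinite}
If $\varphi$ is a nonzero linear functional on $\cV(\cH')$, then
$\varphi\circ f_k\not\equiv0$ for infinitely many $k\in\Pi$.
\end{lemma}

\begin{proof}
Suppose not, and extend $\varphi$ complex linearly. Fix $p$ and a nontrivial
character $\chi$, and choose a primitive $k^0$ which gives $\chi$. Let
$v\in\Gamma^*$ be any vector not parallel to $k^0$. Choose a homomorphism
$\psi:\Gamma^*\to\ZZ$ with $\psi(v)=0$ and $\psi(k^0)>0$. The vectors
\begin{align*}
k^j=k^0+2j\,\psi(k^0)\,v,\qquad j\geq1,
\end{align*}
are images of $k^0$ under automorphisms of $\Gamma^*$, so they are primitive.
They all give $\chi$, and $|k^j|^{-3}Y_{k^j}\to c\,Y(v/|v|,\ii)$. By
\eqref{fk}, for all large $j$,
\begin{align}\label{vanish}
\varphi\Big(h_{\chi,p}\otimes
\mathrm{Re}\big(e^{\pi\ii p\,k^j\cdot\theta}\,Y_{k^j}\big)\Big)=0.
\end{align}

If $\theta=0$, it follows that $\varphi$ vanishes on
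$h_{\chi,p}\otimes\mathrm{Re}\,Y(v/|v|,\ii)$. If $\theta\notin\QQ\Gamma$, then
$v\cdot\theta$ is irrational for all $v\in\Gamma^*$ outside some plane. For
such $v$, the phases in \eqref{vanish} accumulate at every point of the unit
circle, so $\varphi$ vanishes on $h_{\chi,p}\otimes Y(v/|v|,\ii)$.

In both cases the directions $v/|v|$ are dense in the sphere. By
Lemma~\ref{span}(ii), $\varphi$ vanishes on $h_{\chi,p}\otimes\cH'$. By
Lemma~\ref{span}(i), $\varphi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{independence}}
Let $d=\dim\cV(\cH')$. We claim that there are distinct $k_1,\dots,k_d\in\Pi$
and $s_1,\dots,s_d\in(0,1)$ such that the vectors $f_{k_j}'(s_j)$ form a
basis. Indeed, if fewer than $d$ have been chosen, take $\varphi\neq0$
vanishing on them. Lemma~\ref{infinite} gives a new $k$ with
$\varphi\circ f_k\not\equiv0$. Since $f_k(0)=0$, we have
$\varphi(f_k'(s))\neq0$ for some $s\in(0,1)$, and we can continue.

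By the inverse function theorem, the image of the map
$(s_1,\dots,s_d)\mapsto\tau^0+\sum_jf_{k_j}(s_j)$ has nonempty interior. So
its composition with $\cP$ is a nonzero convergent power series. Consequently,
the formal series in independent variables $(s_k)_{k\in\Pi}$,
\begin{align}
\cP\Big(\tau^0+\sum_{k\in\Pi}f_k(s_k)\Big)
=\sum_\alpha c_\alpha\prod_ks_k^{\alpha_k},
\end{align}
is nonzero. Here $\alpha$ runs over the finitely supported families of
nonnegative integers.

We now use Bohr's correspondence between power series and Dirichlet series.
The coefficients in \eqref{fk} grow polynomially in $p|k|$. So
\eqref{expansion} converges absolutely term by term for $\ell>0$, and the same
is true of
\begin{align}
\cP(\tau_\ell)=\sum_\alpha c_\alpha e^{-\pi\ell\,\omega_\alpha},\qquad
\omega_\alpha=\sum_k\alpha_k|k| .
\end{align}
Since $\Gamma$ is generic, the exponents $\omega_\alpha$ are distinct. Only
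finitely many lie below any given bound. Let $\alpha$ have the least exponent
among those with $c_\alpha\neq0$. Then
$e^{\pi\ell\omega_\alpha}\cP(\tau_\ell)\to c_\alpha$ as $\ell\to\infty$. \qed

\section{Proofs of the main theorems}\label{completion}

\begin{proof}[Proof of Theorem~\ref{long}]
Choose $\cH'$ as in Section~\ref{sums}, and let $\cP$ be the polynomial of
Theorem~\ref{bertini}. By Theorem~\ref{independence}, $\cP(\tau_\ell)\neq0$
for large $\ell$, so no configuration is balanced. Now apply
Proposition~\ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A matrix $G\in GL^+(4,\RR)$ identifies the half periods of $G\ZZ^4$ with
$(\ZZ/2)^4$. Let $\cP$ be the polynomial of Theorem~\ref{bertini} for
$\cH'=\cH$, and put
\begin{align}
\mathcal F(G)=\cP(\tau_{G\ZZ^4}).
\end{align}
The lattice sums converge uniformly for complex matrices near any given $G$,
so $\mathcal F$ is real analytic. It is not identically zero, by
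Lemma~\ref{genlem} and Theorem~\ref{independence}. Since $GL^+(4,\RR)$ is
connected, its zero set is closed and has measure zero. Where
$\mathcal F\neq0$, Proposition~\ref{reduction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nolimit}]
By Theorem~\ref{long}, there is a product lattice $L=\Gamma\times\ell\ZZ$ for
which $X_L$ is hyperk\"ahler-rigid. Choose $\gamma\in\Gamma\setminus2\Gamma$,
and define
\begin{align}
\iota(y,t)=(y+\gamma/2,\ -t+\ell/2).
\end{align}
This is an orientation-reversing isometric involution of $\RR^4/L$ which
commutes with $-1$. Neither $\iota$ nor $-\iota$ has a fixed point. So $\iota$
acts freely on $X_L$, and $X'=X_L/\iota$ is a non-orientable flat orbifold
with eight singular points.

Suppose that $X'$ has an Einstein desingularization $(M_n',g_n')$, and apply
Proposition~\ref{structure}. The regions containing the bubbles are
orientable, so each lifts to two isometric copies in the orientation double
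cover $M_n$ of $M_n'$. Over the rest of $M_n'$, this cover is the one induced
by $X_L\to X'$. Hence the $M_n$ form an Einstein desingularization of $X_L$,
and they are K3 surfaces for large $n$. But $M_n$ has an orientation-reversing
diffeomorphism, so its signature is zero. This is a contradiction.
\end{proof}

For Theorem~\ref{one} we need the following estimate, which is proved in
Appendix~\ref{app}.

\begin{proposition}\label{packing}
Let $L\subset\RR^4$ be a lattice with a shortest nonzero vector $b_1$ of
length one. Then
\begin{align}
Z=\sum_{w\in b_1+2L,\ w\neq\pm b_1}|w|^{-6}<1 .
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{one}]
Suppose that such a desingularization exists. After choosing the orientation,
translating by a half period, and scaling, we may assume that $S_-=\{0\}$ and
that $L$ is as in Proposition~\ref{packing}. The point $x=b_1/2$ belongs to
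$S_+$. By Theorem~\ref{limit}, the endomorphism $\tau_L(x)[\zeta_0]$ has a
kernel. On the other hand, \eqref{Kdef} gives
\begin{align*}
\frac1{64}\,\tau_L(x)[\zeta_0]=2[\rho_{b_1}\zeta_0]
+\sum_{w\in b_1+2L,\ w\neq\pm b_1}|w|^{-6}[\rho_w\zeta_0].
\end{align*}
For a unit vector $\xi$, the eigenvalues of $[\xi]$ are $2/3,-1/3,-1/3$. So
the first term on the right has smallest singular value $2/3$, while the sum
has operator norm at most $2Z/3<2/3$. Hence $\tau_L(x)[\zeta_0]$ is
invertible, a contradiction.
\end{proof}

\appendix
\section{Proof of Proposition \ref{packing}}\label{app}

Extend $b_1$ to a basis $b_1,\dots,b_4$ of $L$ which is reduced in the sense
of Korkine and Zolotareff. Its Gram-Schmidt lengths $h_1=1,h_2,h_3,h_4$
satisfy the inequalities $h_{j+1}^2\geq\frac34h_j^2$ and
$h_{j+2}^2\geq\frac23h_j^2$ of \cite{KZ}. Hence
\begin{align}
4h_1^2=4,\qquad4h_2^2\geq3,\qquad4h_3^2\geq\tfrac83,\qquad4h_4^2\geq2.
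\end{align}
For $n\in\ZZ^4$, put
\begin{align*}
w(n)=b_1+2\sum_jn_jb_j,\qquad
q(n)=4n_1^2+3n_2^2+\tfrac83n_3^2+2n_4^2 .
\end{align*}

By Poisson summation, $\sum_{m\in\ZZ}e^{-t(am+c)^2}$ is largest when $c=0$.
Fix $k\geq2$, and consider those $n$ whose last nonzero entry is $n_k$. In the
Gram-Schmidt frame, the $k$-th coordinate of $w(n)$ is $2h_kn_k$. For $j<k$,
the $j$-th coordinate is $2h_jn_j$ plus a function of $n_{j+1},\dots,n_k$.
Summing first over $n_1$, then over $n_2$, and so on, we obtain
\begin{align*}
\sum_ne^{-t|w(n)|^2}\leq\sum_ne^{-tq(n)}\qquad(t>0),
\end{align*}
with both sums over this set of $n$. Now integrate against $\frac12t^2\,dt$,
sum over $k$, and add the multiples of $b_1$. This gives
\begin{align}\label{Zbound}
Z\leq2\sum_{m\geq1}(2m+1)^{-6}+\sum_{(n_2,n_3,n_4)\neq0}q(n)^{-3}.
\end{align}

The first term is $2(\pi^6/960-1)<0.003$. In the second sum, the terms with
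$|n|^2=1$, $2$, and $3$ contribute, respectively,
\begin{align*}
2\Big(\frac1{3^3}+\frac{3^3}{8^3}+\frac1{2^3}\Big)&<0.430,\\
4\Big(\frac1{7^3}+\frac{3^3}{20^3}+\frac1{6^3}+\frac{3^3}{17^3}
+\frac1{5^3}+\frac{3^3}{14^3}\Big)&<0.138,\\
8\Big(\frac{3^3}{29^3}+\frac1{9^3}+\frac{3^3}{26^3}
+\frac{3^3}{23^3}\Big)&<0.050.
\end{align*}
For the remaining terms we use $q(n)\geq2|n|^2$. By Jacobi's four-square
theorem,
\begin{align*}
\sum_{n\in\ZZ^4\setminus\{0\}}|n|^{-6}=\frac{15}2\,\zeta(2)\zeta(3)<14.83,
\end{align*}
where $\zeta$ is the Riemann zeta function. There are $8$, $24$, and $32$
vectors in $\ZZ^4$ with $|n|^2=1$, $2$, and $3$. So the terms with
$|n|^2\geq4$ contribute at most
\begin{align*}
\frac18\Big(14.83-8-\frac{24}{8}-\frac{32}{27}\Big)<0.331.
\end{align*}
Adding these five bounds, we conclude from \eqref{Zbound} that $Z<0.952$. \qed

\end{document}
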